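# The dispersive estimate for Schrödinger operators in the plane: optimal decay and a complete threshold criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ on $\mathbb R^2$, where $V$ is in the Kato class and $\int |V|\log(e+|x|)\,dx<\infty$. We prove that $\|e^{itH}P_{ac}\|_{L^1\to L^\infty}\le C|t|^{-1}$ if and only if $H$ has no p-wave resonance. Zero eigenvalues and s-wave resonances are allowed. The logarithmic weight cannot be replaced by any weight of smaller order. For $V\ge0$ it can be dropped.

## 1. Introduction

Let $V$ be real, let $H=-\Delta+V$ on $L^2(\mathbb R^2)$, and let $P_{ac}$ be the projection onto the absolutely continuous subspace. We study the estimate
$$\|e^{itH}P_{ac}f\|_\infty\le C|t|^{-1}\|f\|_1\qquad(t\ne0,\ f\in L^1\cap L^2).\tag{D}$$

### Previous results

Write $\langle x\rangle=(1+|x|^2)^{1/2}$. To my knowledge, the best results on (D) for general decaying potentials assume $|V|\lesssim\langle x\rangle^{-\beta}$ and are the following.

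* Schlag [S] proved (D) for $\beta>3$ when zero is regular, that is, when $H\psi=0$ has no nonzero bounded solution (see [JN]).
* Erdoğan and Green [EG] proved (D) for $\beta>4$ when the only obstruction at zero is an s-wave resonance. For a zero eigenvalue without resonances, and $\beta>11$, they obtained the rate $|t|^{-1}$ between polynomially weighted spaces.
* Cheng, Miao and Yao [CMY] showed, for $\beta>8$ and a zero eigenvalue, that the wave operators are bounded on $L^\infty$ exactly when there is an s-wave resonance, there is no p-wave resonance, and certain second moments vanish. This gives (D) in that subcase.

There are several related results. For rapidly decaying $V$, Yajima [Y] proved that the wave operators are bounded on all $L^p$, $1<p<\infty$, if and only if there is no p-wave resonance. This does not reach (D). Moulin [M] treated high energies under an integral condition. Beceanu [B] treated the wave equation for almost critical potentials when zero is regular. In dimension three, Beceanu and Goldberg [BG] reached a scaling-critical class.

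### New results

Put $\rho(x)=\log(e+|x|)$ and $k(x)=1+\log^+(1/|x|)$. Let $\mathcal K$ be the set of real $V\in L^1(\mathbb R^2)$ satisfying the Kato condition
$$\lim_{\delta\to0}\ \sup_x\int_{|x-y|<\delta}k(x-y)|V(y)|\,dy=0,$$
and let $\mathcal K_{\log}=\{V\in\mathcal K:\rho V\in L^1\}$. The Kato condition holds if $V\in L^p$ for some $p>1$.

A *zero mode* is a continuous distributional solution of $\Delta\psi=V\psi$. It is an *s-wave resonance* if it has a finite nonzero limit at infinity. It is a *p-wave resonance* if it tends to $0$ at infinity and is not in $L^2$. By Lemma 8 these are the usual notions.

**Theorem 1.** *Let $V\in\mathcal K_{\log}$. Then (D) holds if and only if $H$ has no p-wave resonance.*

**Theorem 2.** *If $V\in\mathcal K$ and $V\ge0$, then (D) holds.*

**Theorem 3.** *Let $w\ge0$ be measurable, with $w(x)=o(\log|x|)$ at infinity. There is a smooth radial $V\in\mathcal K$ with*
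$$\int w|V|<\infty,\qquad |V|\lesssim\langle x\rangle^{-2}\rho^{-2},$$
*such that $H\ge0$, $H$ has no nonzero bounded zero mode, and (D) fails.*

Thus the conditions $\beta>3,4,8,11$ can all be replaced by $|V|\lesssim\langle x\rangle^{-2}\rho^{-\gamma}$ with $\gamma>2$, and $\gamma=2$ is not enough. Theorem 1 also permits local singularities. For general zero eigenvalues it appears to be new even when $V\in C_c^\infty$.

No assumption on positive energies is needed, because we prove that $V\in\mathcal K$ has no positive eigenvalues. Compare [IJ, KT], which assume local $L^p$ conditions.

### Method

We estimate the spectral density in a dilation-invariant Banach algebra of functions of the frequency. The use of Wiener-type inversion follows [BG]. At low energy we prove an a priori estimate in this algebra instead of expanding the resolvent. The subtraction of $\log\langle x\rangle$ from the Green function is taken from [S], and the role of the kernel $|x|^2\log|x|$ for eigenfunctions goes back to [JN]. Section 3 uses Faddeev's Green functions, the $\bar\partial$-equation of fixed-energy inverse scattering (see [N]), and the Carleman–Vekua similarity principle.

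## 2. Preliminaries

Let $C_b$ be the space of bounded continuous functions on $\mathbb R^2$, and $C_0$ the subspace of those vanishing at infinity. We use the same letter for a kernel and its operator. Put
$$\|W\|_K=\sup_x\int k(x-y)|W(y)|\,dy,\qquad \kappa(x,y)=k(x-y)+\rho(y).$$
Let $V\in\mathcal K$. Splitting the integral at $|x-y|=\delta$ shows that $\|V\|_K<\infty$, and that
$$\|d_nV\|_K\to0\quad\text{if the $d_n$ are uniformly bounded and }d_n\to0\text{ a.e.}\tag{2.1}$$
For $V\in\mathcal K_{\log}$, both statements hold with $\kappa(x,y)$ in place of $k(x-y)$.

We use the following standard facts [Si]. The function $|V|$ is infinitesimally form bounded with respect to $-\Delta$. The operator $H$ has form domain $H^1$ and essential spectrum $[0,\infty)$. By Cauchy–Schwarz, $Vf\in L^1\cap H^{-1}$ for bounded $f$. In particular, zero modes lie in $H^1_{loc}$.

For $\operatorname{Im}\lambda\ge0$, $\lambda\neq0$, let $R_\lambda(x)=\frac i4H_0^{(1)}(\lambda|x|)$ be the convolution kernel of the outgoing free resolvent. For $\lambda>0$ we have $\operatorname{Im}R_\lambda(x)=\frac14J_0(\lambda|x|)$. Also
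$$R_1(x)=e^{i|x|}\omega(|x|),\qquad |(r\partial_r)^j\omega(r)|\le C_j\,k(r)(1+r)^{-1/2}.\tag{2.2}$$

The operator $R_\lambda V:C_b\to C_0$ is compact and norm continuous in $\lambda$. Indeed, restrict $y$ to a large ball and replace the logarithmic singularity by a continuous truncation. This changes the operator little in norm, locally uniformly in $\lambda$. The new kernel is continuous and vanishes as $|x|\to\infty$, so Arzelà–Ascoli applies.

For $V\in\mathcal K_{\log}$, the same argument shows that $NV:C_b\to C_0$ is compact, where
$$N(x,y)=\frac1{2\pi}\log\frac{\langle x\rangle}{|x-y|},\qquad |N|\lesssim\kappa.$$

## 3. Positive energies

**Proposition 4.** *If $V\in\mathcal K$ and $\lambda>0$, then $1+R_\lambda V$ is invertible on $C_b$.*

*Proof.* By scaling we may take $\lambda=1$.

**Step 1: Faddeev's kernels.** For $z=\theta+i\sigma$ put $e_z(x)=e^{i(x_1\cos z+x_2\sin z)}$. Then $\overline{e_z}=e_{\bar z+\pi}$. For $\sigma\ge0$ define
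$$\Gamma_z(x)=R_1(x)-\frac i{4\pi}\int_z^{\bar z+\pi}e_w(x)\,dw .$$
Clearly $\partial_z\Gamma_z=\frac i{4\pi}e_z$. We claim that $\Gamma_z$ is real and that
$$|\Gamma_z(x)|\le C_0\,k(x)|e_z(x)|\tag{3.1}$$
with an absolute constant $C_0$.

By rotation it suffices to take $\theta=0$, so that $|e_z(x)|=e^{-x_2\sinh\sigma}$. Integrating along the path $i\sigma\to0\to\pi\to\pi-i\sigma$ gives
$$\Gamma_{i\sigma}(x)=\Gamma_0(x)-\frac1{2\pi}\int_0^\sigma\cos(x_1\cosh s)e^{-x_2\sinh s}\,ds .$$
The function $\Gamma_0$ is real by the integral formula for $J_0$, and $|\Gamma_0|\lesssim k$. For $x_2>0$, Sommerfeld's representation of the Hankel function reads
$$\Gamma_0(x)=\frac1{2\pi}\int_0^\infty\cos(x_1\cosh s)e^{-x_2\sinh s}\,ds.$$
For $x_2<0$ we have $|e_z(x)|\ge1$. So it suffices to bound
$$\int_J\cos(x_1\cosh s)\,e^{-|x_2||\sinh s-\sinh\sigma|}\,ds,\qquad J=[0,\sigma]\ \text{ or }\ J=[\sigma,\infty).$$

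Taking absolute values, substituting $\mu=\sinh s$ and splitting at $\mu=1/|x_2|$ gives the bound $Ck(x_2)$. On the other hand, the integral of $\cos(x_1\cosh s)$ over any interval in $[0,\infty)$ is $O(k(x_1))$: integrate by parts where $|x_1|\sinh s\ge1$. Since the exponential is monotone on $J$, we also get the bound $Ck(x_1)$. As $\min(k(x_1),k(x_2))\lesssim k(x)$, this proves (3.1).

**Step 2: reduction to a small potential.** By the Fredholm alternative, it suffices to show that $f+R_1Vf=0$ with $f\in C_b$ forces $g:=Vf=0$.

The number $\int(R_1g)\bar g=-\int V|f|^2$ is real. Its imaginary part equals $\frac1{8\pi}\int_0^{2\pi}|\int e_\theta(-y)g(y)\,dy|^2d\theta$. Hence, for every real $\theta$,
$$\int e_\theta(-y)g(y)\,dy=0,\qquad g+V\Gamma_\theta g=0.\tag{3.2}$$
The real and imaginary parts of $g$ also satisfy (3.2). So suppose that $g\in L^1$ is real, nonzero, and satisfies (3.2).

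Let $r_*\in(0,\infty]$ be the least radius outside which $g=0$ a.e. By (2.1) we can choose $0<r<r_*$ such that $W=V1_{\{r<|x|<r_*\}}$ satisfies $C_0\|W\|_K\le\frac12$. With $g_0=g1_{\{|x|\le r\}}$ we then have
$$(1+W\Gamma_\theta)g=g_0.$$
We will show that $g=0$ for $|x|>r$, contradicting the choice of $r_*$.

For $n>r$ let $W_n=W1_{\{|x|<n\}}$, and write $|h|_z=\int|e_z(-y)h(y)|\,dy$. By (3.1), $|W_n\Gamma_zh|_z\le\frac12|h|_z$. Define
$$h^n_z=(1+W_n\Gamma_z)^{-1}g_0,\qquad F_n(z)=\int e_z(-y)h^n_z(y)\,dy .$$
The function $h_z^n$ is real, and it depends smoothly on $z$ as an element of $L^1(|x|<n)$. Moreover
$$|F_n(z)|\le|h_z^n|_z\le2\|g_0\|_1e^{r\sinh\sigma}.\tag{3.3}$$
For real $\theta$,
$$h^n_\theta-g=(1+W_n\Gamma_\theta)^{-1}(W-W_n)\Gamma_\theta g\to0$$
in $L^1$, uniformly in $\theta$. By (3.2), $F_n\to0$ uniformly on $\mathbb R$.

**Step 3: the $\bar\partial$ argument.** Differentiation gives
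$$\partial_zh^n_z=-\tfrac i{4\pi}F_n(z)\,(1+W_n\Gamma_z)^{-1}(W_ne_z).$$
Since $h^n_z$ is real,
$$|\partial_{\bar z}h_z^n|_z=|\partial_zh^n_z|_z\le\|V\|_1|F_n(z)|.\tag{3.4}$$
Since $e_z$ is holomorphic in $z$, it follows that $\partial_{\bar z}F_n=a_nF_n$ with $|a_n|\le\|V\|_1$.

Fix an upper half-disc $D$ centred at $0$. The functions $u_n=(\pi z)^{-1}*(a_n1_D)$ are continuous, uniformly bounded and in $H^1_{loc}$, and $\partial_{\bar z}u_n=a_n$ in $D$. So the functions $e^{-u_n}F_n$ are holomorphic and uniformly bounded in $D$, and they tend to zero uniformly on its diameter. By the two-constants theorem, $F_n\to0$ pointwise in $D$.

Integrating (3.4) along vertical segments now shows that $h_z^n\to g$ in $L^1_{loc}$ for every $z$ with $\sigma\ge0$. By (3.3),
$$\int e^{(y\cdot\nu-r)\sinh\sigma}|g(y)|\,dy\le2\|g_0\|_1$$
for all unit vectors $\nu$ and all $\sigma\geq0$. Letting $\sigma\to\infty$ gives $g=0$ a.e. on $\{|y|>r\}$. ∎

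Put $\Omega_\lambda=(1+R_\lambda V)^{-1}$ and $\overline\Omega_\lambda h=\overline{\Omega_\lambda\bar h}$. Define
$$\mathcal E(\lambda;x,y)=\overline\Omega_\lambda^{(y)}\,\Omega_\lambda^{(x)}J_0(\lambda|x-y|),$$
where the superscripts indicate the variable acted on.

**Corollary 5.** *For $V\in\mathcal K$ we have $P_{ac}=1_{(0,\infty)}(H)$. For $\phi\in C_c^\infty$ and $\chi\in C_c(0,\infty)$,*
$$\langle\chi(\sqrt H)P_{ac}\phi,\phi\rangle=\frac1{2\pi}\int_0^\infty\chi(\lambda)\lambda\iint\mathcal E(\lambda;x,y)\phi(x)\overline{\phi(y)}\,dx\,dy\,d\lambda.\tag{3.5}$$

*Proof.* The operator $\Omega_\lambda$ exists and is continuous on a neighbourhood of $(0,\infty)$ in the closed upper half-plane. Let $u=\Omega_\lambda R_\lambda\phi$ and $g=\phi-Vu$, so that $u=R_\lambda g$. For $\operatorname{Im}\lambda>0$ we have $u\in H^1$, and hence $u=(H-\lambda^2)^{-1}\phi$. Thus $\langle(H-\lambda^2)^{-1}\phi,\phi\rangle$ extends continuously to $\lambda>0$. So the positive spectrum is absolutely continuous.

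For $\lambda>0$,
$$\operatorname{Im}\int u\bar\phi=\operatorname{Im}\int(R_\lambda g)\bar g=\frac14\iint J_0(\lambda|x-y|)g(x)\overline{g(y)}\,dx\,dy.$$
By the symmetry of $R_\lambda$, $\int g\,(1+R_\lambda V)f=\int\phi f$ for $f\in C_b$. Equivalently, $\int gh=\int\phi\,\Omega_\lambda h$ for $h\in C_b$. Apply this in each variable and use Stone's formula. ∎

## 4. A Banach algebra

An *atom* is a function $e^{is\lambda}a(\lambda)$ on $(0,\infty)$, with $s\in\mathbb R$ and $a\in C^2$, such that
$$\sum_{j=0}^2\frac1{j!}\sup_{\lambda>0}\,(1+\lambda|s|)^{1/2}|(\lambda\partial_\lambda)^ja(\lambda)|\le1 .$$
The set of atoms contains $1$. It is closed under products, complex conjugation and dilations.

For an interval $I\subset(0,\infty)$, let $\mathcal M(I)$ be the set of complex measures $\nu$ with compact support in $I$ such that $|\int A\,d\nu|\le1$ for every atom $A$. For continuous $F$ put
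$$\|F\|_I=\sup_{\nu\in\mathcal M(I)}\Big|\int F\,d\nu\Big|,\qquad\|F\|_*=\|F\|_{(0,\infty)}.$$
These norms are always taken in the variable $\lambda$.

The norm $\|\cdot\|_I$ dominates the supremum norm on $I$, and it is the supremum of the norms over compact subintervals. It is lower semicontinuous under locally uniform convergence. This gives completeness, and also measurability in parameters. Minkowski's integral inequality holds by Fubini's theorem.

If $\nu\in\mathcal M(I)$ and $A$ is an atom, then $A\nu\in\mathcal M(I)$. Hence $F\nu\in\|F\|_I\,\mathcal M(I)$. This yields
$$\|FG\|_I\le\|F\|_I\|G\|_I,\qquad \|\chi G\|_I\le\|\chi\|_I\|G\|_{I\cap J}\ \text{ if }\operatorname{supp}\chi\subset J.\tag{4.1}$$
In particular, estimates on finitely many overlapping intervals can be glued by a partition of unity.

Multiplying by a cutoff shows that, for $0\le\alpha<\beta\le\infty$,
$$\|e^{is\lambda}a\|_{(\alpha,\beta)}\lesssim\max_{j\le2}\ \sup_{\alpha/2<\lambda<2\beta}(1+\lambda|s|)^{1/2}|(\lambda\partial_\lambda)^ja|.\tag{4.2}$$

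For a function $f(\lambda,x)$ we write $\|f\|_I=\sup_x\|f(\cdot,x)\|_I$. Let $X(I)$ be the Banach space of continuous $f:I\to C_b$ with $\|f\|_I<\infty$. For such $f$,
$$\|f\|_I=\sup_{\nu\in\mathcal M(I)}\Big\|\int f\,d\nu\Big\|_\infty.\tag{4.3}$$
So a bounded operator on $C_b$ that does not depend on $\lambda$ acts on $X(I)$ with the same bound.

Fix $\chi_n\in C_c^\infty(0,\infty)$ with $\chi_n\to1$ pointwise and with $(\lambda\partial_\lambda)^j\chi_n$ uniformly bounded for $j\le2$. Put $\ell(\lambda)=\log(1/\lambda)$.

**Lemma 6.**

(a) *Uniformly in $n$, $\ \big|\int_0^\infty e^{it\lambda^2}\lambda\chi_n(\lambda)F(\lambda)\,d\lambda\big|\lesssim|t|^{-1}\|F\|_*$.*

(b) *If $F$ is smooth near $\lambda_0>0$, then $\|F-F(\lambda_0)\|_{(\lambda_0-\delta,\lambda_0+\delta)}\to0$ as $\delta\to0$.*

(c) *If $I\subset(0,\frac14)$, then $\|\ell F\|_I\lesssim\int_0^1\|F\|_{I\cap(0,\delta)}\,\frac{d\delta}\delta$.*

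*Proof.* (a) By the definition of the norm, it suffices to treat an atom $F=e^{is\lambda}a$. By scaling we may take $|t|=1$. Decompose smoothly into dyadic pieces $\lambda\sim M$.

* A piece with $M\le1$ contributes $O(M^2)$.
* There are boundedly many $M>1$ comparable to $|s|$. By van der Corput's lemma, each contributes $O(M(M|s|)^{-1/2})=O(1)$.
* On every other piece the derivative of the phase has size $\gtrsim M$. Two integrations by parts give $O(M^{-2})$.

The sum is bounded.

(b) Write $F-F(\lambda_0)=(\lambda-\lambda_0)F_1$ with $F_1$ smooth. On the interval, $\lambda-\lambda_0=\delta\varphi((\lambda-\lambda_0)/\delta)$ for a fixed $\varphi\in C_c^\infty$. By Fourier inversion and (4.2), this function has norm
$$\lesssim\delta\int|\hat\varphi(s)|(1+|s|/\delta)^{1/2}ds\lesssim\delta^{1/2}.$$

(c) Let $\chi$ be smooth, equal to $1$ on $(0,\frac14]$ and to $0$ on $[\frac12,\infty)$. On $I$ we have $\ell=\int_0^1\chi(\lambda/\delta)\frac{d\delta}\delta+\text{const}$. Apply (4.1). The constant term is controlled by the range $\delta>\frac14$. ∎

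### Bounds for Bessel kernels

Let $\mathcal P$ be the class of functions $p=p_0+e^{i|x|}p_++e^{-i|x|}p_-$ on $\mathbb R^2\setminus\{0\}$ such that, for all $\alpha$,
$$|\partial^\alpha p_0|\lesssim|x|^{-|\alpha|},\qquad|\partial^\alpha p_\pm|\lesssim\langle x\rangle^{-1/2}|x|^{-|\alpha|}.$$
By (4.2),
$$\sup_x\|p(\lambda x)\|_*<\infty\qquad(p\in\mathcal P).\tag{4.4}$$

Put $\Theta(x)=R_1(x)+\frac1{2\pi}\log|x|$ and $Q(x)=\frac1{8\pi}|x|^2\log|x|$. The series for the Hankel function gives
$$\Theta(x)=c_0+c_1|x|^2+Q(x)+\Xi(x),\tag{4.5}$$
where $\Xi(x)=|x|^4\big(\xi_1(|x|^2)+\xi_2(|x|^2)\log|x|\big)$ with $\xi_1,\xi_2$ entire. By (4.5) near $0$ and (2.2) near infinity, the following functions belong to $\mathcal P$:
$$\partial^\alpha[J_0(|x|)],\quad\Theta-\tfrac1{2\pi}\log\langle x\rangle,\quad\nabla\Theta,\quad|x|^{-1}\nabla^2\Xi,\quad\nabla^2\Xi+\tfrac1{4\pi}\log\langle x\rangle\,\mathrm{Id}.$$

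Let $E_\lambda(x,y)=\Theta(\lambda(x-y))-\Theta(\lambda x)$. Then, for all $\varepsilon>0$,
$$\|E_\lambda(x,y)\|_{(0,\varepsilon)}\lesssim\log(1+\varepsilon|y|),\qquad\|(\nabla^2\Xi)(\lambda y)\|_{(0,\varepsilon)}\lesssim\log(1+\varepsilon|y|).\tag{4.6}$$
To see this, note first that both norms are $O(\varepsilon|y|)$. This follows from $\|\lambda\|_{(0,\varepsilon)}\lesssim\varepsilon$ and from (4.4) for $\nabla\Theta$ and $|x|^{-1}\nabla^2\Xi$. Both norms are also $O(1+\log(1+\varepsilon|y|))$. Here we apply (4.2) to $\log(\langle\lambda(x-y)\rangle/\langle\lambda x\rangle)$ and to $\log\langle\lambda y\rangle$, and (4.4) to the remaining terms.

## 5. Energies away from zero

**Proposition 7.** *Let $V\in\mathcal K$ and $\varepsilon>0$. Then $\|\Omega_\lambda h\|_I\le C_\varepsilon\|h\|_I$ for all intervals $I\subset[\varepsilon,\infty)$ and all $h\in X(I)$.*

*Proof.* By (2.2) and (4.2), $\|R_\lambda(x)\|_I\le C_\varepsilon k(x)$. So $R_\lambda V$ is bounded on $X(I)$. By compactness and gluing, it suffices to treat a neighbourhood of infinity and a neighbourhood of each $\lambda_0>0$.

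Let $I\subset(L,\infty)$ with $L\ge2$. Applying (4.2) with $s=|x|+|y|$ gives
$$\|R_\lambda(x)R_\lambda(y)\|_I\lesssim k(x)k(y)\big[(1+L|x|)^{-1/2}+(1+L|y|)^{-1/2}\big].$$
So the norm of $(R_\lambda V)^2$ on $X(I)$ is at most
$$C\|V\|_K\sup_x\int k(x-y)(1+L|x-y|)^{-1/2}|V(y)|\,dy.$$
By the Kato condition this tends to $0$ as $L\to\infty$. For large $L$ the Neumann series for $\Omega_\lambda$ therefore converges on $X(I)$.

Now let $I\subset I_\delta=(\lambda_0-\delta,\lambda_0+\delta)$, and put $D=(R_\lambda-R_{\lambda_0})V$. Then
$$\|Df(\cdot,x)\|_I\le d_\delta(x)\|f\|_I,\qquad d_\delta(x)=\int\|R_\lambda(x-y)-R_{\lambda_0}(x-y)\|_{I_\delta}|V(y)|\,dy.$$
The functions $d_\delta$ are uniformly bounded. They tend to $0$ pointwise by Lemma 6(b) and dominated convergence. So the operators $D^2$ and $R_{\lambda_0}VD$ have norm $O(\|d_\delta V\|_K)$ on $X(I)$, and this tends to $0$ by (2.1). The same is then true of
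$$D\Omega_{\lambda_0}D=D^2-D\Omega_{\lambda_0}R_{\lambda_0}VD.$$
Hence $\Omega_\lambda=\Omega_{\lambda_0}\sum_j(-D\Omega_{\lambda_0})^j$ converges on $X(I)$ for small $\delta$. ∎

## 6. Zero modes

In this section $V\in\mathcal K_{\log}$. Let $Z$ be the space of zero modes in $C_0$. From now on $\zeta_R=\zeta(\cdot/R)$, where $\zeta\in C_c^\infty(|x|<2)$ equals $1$ on the unit disc.

**Lemma 8.**

(a) *A function $\psi\in C_b$ is a zero mode if and only if $\int V\psi=0$ and $\psi+NV\psi$ is constant. The constant is the limit of $\psi$ at infinity. In particular, $\dim Z<\infty$.*

(b) *If $\psi\in Z$, then $|\psi|\lesssim\langle x\rangle^{-1}$. If also $\psi\in L^2$, then $\int yV\psi\,dy=0$ and $|\psi|\lesssim\langle x\rangle^{-2}$.*

(c) *For $\psi\in Z\cap L^2$ put $\eta=Q*(V\psi)$. Then $|\eta|\lesssim\rho$, and $\int\eta V\tilde\psi=\int\psi\tilde\psi$ for all $\tilde\psi\in Z\cap L^2$.*

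*Proof.* (a) With $g=V\psi$ we have
$$\tfrac1{2\pi}\log|\cdot|*g=\tfrac1{2\pi}\log\langle x\rangle\int g-Ng.$$
If $\psi$ is a zero mode, then $\psi-\frac1{2\pi}\log|\cdot|*g$ is harmonic and $O(\rho)$, hence constant. Boundedness of $\psi$ then forces $\int g=0$. The converse follows by applying $\Delta$. The remaining claims hold because $NV:C_b\to C_0$ is compact.

(b) We may take $\psi$ real. Identify $\mathbb R^2$ with $\mathbb C$, and put
$$L_1=\log|1-y/x|,\qquad L_2=L_1+\operatorname{Re}(y/x).$$
Considering $|y|\le|x|/2$ and $|y|>|x|/2$ separately, we find
$$|L_j|\lesssim\kappa(x,y)\min\big(|y/x|^{j-1},|y/x|^j\big)\qquad(|x|\ge1,\ j=1,2).\tag{6.1}$$

Suppose that $\psi=O(|x|^{1-j})$ and $\psi=\frac1{2\pi}\int L_jV\psi\,dy$. We claim that $\psi=O(|x|^{-j})$. The part $|y|\le r$ of the integral is $O(|x|^{-j})$. For large $r$, by (6.1) and (2.1), the part $|y|>r$ defines an operator of norm at most $\frac12$ on both $|x|^{1-j}L^\infty(|x|>r)$ and $|x|^{-j}L^\infty(|x|>r)$. The Neumann series proves the claim.

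By (a), the claim applies with $j=1$. So $d=\int yV\psi\,dy$ converges absolutely, and
$$2\pi\psi(x)=-\operatorname{Re}(d/x)+\int L_2V\psi\,dy .$$
The last integral is at most $C|x|^{-1}\int\kappa\min(1,|y/x|)|V|\,dy=o(|x|^{-1})$. If $\psi\in L^2$, then necessarily $d=0$, and the claim applies with $j=2$.

(c) The moments of $V\psi$ of order $0$ and $1$ vanish, and $|y|^2|V\psi|\lesssim|V|$. Also $|\nabla^2Q(x)|\lesssim1+|\log|x||$, and
$$\int_0^1\big|\log|x-\tau y|\big|\,d\tau\lesssim\rho(x)+\rho(y)+k(y).$$
Taylor's formula therefore gives $|\eta|\lesssim\rho$.

Since $\Delta Q=\frac1{2\pi}(\log|x|+1)$, we have $\Delta\eta=\psi$. Interior estimates then give $|\nabla\eta|\lesssim\rho$. Finally,
$$\int\zeta_R\eta V\tilde\psi=\int\tilde\psi\,\Delta(\zeta_R\eta)=\int\zeta_R\psi\tilde\psi+O(R^{-1}\log R).$$
Let $R\to\infty$. ∎

Suppose that there is no p-wave resonance, so that $Z\subset L^2$. Choose a real basis $(\psi_j)$ of $Z$, and put $\eta_j=Q*(V\psi_j)$. By Lemma 8, the bounded map
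$$f\mapsto\Big(f+NVf,\ \int Vf,\ \Big(\int\eta_jVf\Big)_j\Big)$$
is injective on $C_b$. Since $NV$ is compact, the map is bounded below. Applying this to $\int f\,d\nu$ and using (4.3), we obtain
$$\|f\|_I\lesssim\|f+NVf\|_I+\Big\|\int Vf\Big\|_I+\sum_j\Big\|\int\eta_jVf\Big\|_I\tag{6.2}$$
for $f\in X(I)$, with a constant independent of $I$.

## 7. Low energies

For a continuous map $h:(0,\infty)\to C_b^2(\mathbb R^2)$ put
$$[h]=\sum_{|\alpha|\le2}\|\lambda^{-|\alpha|}\partial_x^\alpha h\|_* .$$

**Proposition 9.** *Suppose that $V\in\mathcal K_{\log}$ and there is no p-wave resonance, or that $0\le V\in\mathcal K$. Then $\|\Omega_\lambda h\|_*\lesssim[h]$.*

Let $[h]<\infty$, and put
$$f=\Omega_\lambda h,\qquad m(\lambda)=\int Vf\,dy.$$
By Proposition 7 and gluing, it suffices to prove $\|f\|_I\lesssim[h]$ uniformly over compact intervals $I\subset(0,\varepsilon)$, for one small $\varepsilon<\frac14$.

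Fix such an $I$ and write $\|\cdot\|=\|\cdot\|_I$. Proposition 7 shows that $\|f\|<\infty$. Below, $o(1)$ denotes a quantity that tends to $0$ with $\varepsilon$, uniformly in $I$ and $h$. Implicit constants do not depend on $I$, $h$ or small $\varepsilon$. It is enough to show
$$\|f\|\lesssim[h]+o(1)\|f\|.\tag{7.1}$$

### Proof for $V\in\mathcal K_{\log}$

We have the exact decomposition
$$R_\lambda(x-y)=N(x,y)+a_\lambda(x)+E_\lambda(x,y),\qquad a_\lambda(x)=\Theta(\lambda x)-\tfrac1{2\pi}\log(\lambda\langle x\rangle).$$
Thus, by (4.6) and dominated convergence,
$$f+NVf+m\,a_\lambda=h-E_\lambda Vf,\qquad\|E_\lambda Vf\|\le o(1)\|f\|.\tag{7.2}$$

Up to a term covered by (4.4), $2\pi a_\lambda(x)$ equals $\log\frac{\langle\lambda x\rangle}{\lambda\langle x\rangle}$. This function lies in $[0,\ell]$, and its first two $\lambda\partial_\lambda$-derivatives are bounded. So (4.2) gives $\|a_\lambda/\ell\|\lesssim1$, and it also gives $\|1/\ell\|=o(1)$. For fixed $x$, the function $a_\lambda(x)-\ell/2\pi$ has bounded norm. In summary,
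$$\|a_\lambda/\ell\|\lesssim1,\qquad\Big\|\frac{a_\lambda(x)}\ell-\frac1{2\pi}\Big\|=o(1)\ \text{ for each }x.\tag{7.3}$$

We shall also use the following identity, which follows from $h=(1+R_\lambda V)f$ and the symmetry of $R_\lambda$:
$$\int V\psi\,h=\int u\,Vf,\qquad\text{where }u=\psi+R_\lambda V\psi,\quad\psi\in C_b.\tag{7.4}$$

**Step 1.** We claim that
$$\|\ell m\|\lesssim[h]+o(1)\|f\|.\tag{7.5}$$

*Case A: there is no s-wave resonance.* The operator $v\mapsto(v+NVv,\int Vv)$ from $C_b$ to $C_b\oplus\mathbb C$ is Fredholm, so its range is closed. By Lemma 8(a), the range does not contain $(1,0)$. By Hahn–Banach there are $\mu\in C_b^*$ and $c\in\mathbb C$ such that
$$\mu(1)=1,\qquad\mu(v+NVv)=c\int Vv\quad(v\in C_b).$$
The restriction of $\mu$ to $C_0$ is a finite measure, and $NVv\in C_0$. Fubini's theorem therefore shows that
$$\mu(v)=c\int Vv-\mu(NVv)=\int wv$$
for some $w\in L^1$.

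Applying $\mu$ to (7.2) gives
$$\ell m\cdot\frac{c+\int wa_\lambda}{\ell}=\int w\,(h-E_\lambda Vf).$$
By (7.3) and dominated convergence, the fraction differs from $\frac1{2\pi}$ by $o(1)$ in norm. This proves (7.5).

*Case B: there is an s-wave resonance $\psi$.* Normalize it so that $\psi+NV\psi=1$. Since $\int V\psi=0$, the function $u$ in (7.4) equals $1+E_\lambda V\psi$. In particular $\|u(\cdot,0)-1\|=o(1)$. We rewrite (7.4) as
$$u(\lambda,0)\,m=\int V\psi(y)\big(h(\lambda,y)-h(\lambda,0)\big)dy-\iint Vf(x)\,B_\lambda(x,y)\,V\psi(y)\,dx\,dy,\tag{7.6}$$
where $B_\lambda(x,y)=E_\lambda(x,y)-E_\lambda(0,y)$.

We have $\|h(\cdot,y)-h(\cdot,0)\|_{(0,\delta)}\lesssim\min(1,\delta|y|)[h]$. So Lemma 6(c) gives
$$\|\ell\,(h(\cdot,y)-h(\cdot,0))\|\lesssim\rho(y)[h].$$

Since $\Theta$ is even, $B_\lambda(x,y)$ is symmetric in $x$ and $y$. So (4.6) and Lemma 6(c) give
$$\|\ell B_\lambda(x,y)\|\lesssim\int_0^1\log\big(1+\min(\delta,\varepsilon)\min(|x|,|y|)\big)\frac{d\delta}\delta\lesssim\rho(x)\rho(y).$$
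For fixed $x,y$, the middle expression tends to $0$ with $\varepsilon$. Now multiply (7.6) by $\ell$. Since $\rho V\in L^1$, dominated convergence gives (7.5).

**Step 2.** We claim that, for each $j$,
$$\Big\|\int\eta_jVf\Big\|\lesssim[h]+o(1)\|f\|.\tag{7.7}$$
Use (7.4) with $\psi=\psi_j$, and put $g=V\psi_j$. By Lemma 8, the moments of $g$ of order $0$ and $1$ vanish, and $|y|^2|g|\lesssim|V|$. Taylor's formula therefore gives
$$\Big\|\lambda^{-2}\int gh\Big\|\lesssim[h].$$

Moreover $\psi_j=\frac1{2\pi}\log|\cdot|*g$, so $u(\lambda,x)=\int\Theta(\lambda(x-y))g(y)\,dy$. By (4.5),
$$\lambda^{-2}u(\lambda,x)=\Big(c_1-\frac\ell{8\pi}\Big)\int|y|^2g\,dy+\eta_j(x)+r(\lambda,x),$$
where
$$r(\lambda,x)=\int\!\!\int_0^1(1-\tau)\;y\cdot(\nabla^2\Xi)(\lambda(x-\tau y))\,y\;g(y)\,d\tau\,dy .$$
By (4.6), $\|r(\cdot,x)\|\lesssim\log(1+\varepsilon|x|)+o(1)$, with $o(1)$ independent of $x$. Hence $\|\int rVf\|\le o(1)\|f\|$.

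Dividing (7.4) by $\lambda^2$ now gives
$$\Big\|\int\eta_jVf\Big\|\lesssim[h]+\|\ell m\|+o(1)\|f\|.$$
Together with (7.5), this proves (7.7).

**Step 3.** By (7.2), (7.3) and (7.5),
$$\|f+NVf\|+\|m\|\lesssim[h]+o(1)\|f\|.$$
Inserting this and (7.7) into (6.2) gives (7.1). ∎

### Proof for $0\le V\in\mathcal K$

By the Feynman–Kac formula [Si], $e^{-tH}$ has a continuous symmetric kernel $p_t$. This kernel lies between $0$ and the free heat kernel, and it satisfies Duhamel's formula. For $\lambda\ge0$ put
$$G_\lambda(x,y)=\int_0^\infty e^{-\lambda^2t}p_t(x,y)\,dt.$$
For $\lambda>0$, Duhamel's formula gives the kernel identity $R_{i\lambda}=G_\lambda+G_\lambda VR_{i\lambda}$.

Integrate this identity in the second variable and use $\int R_{i\lambda}=\lambda^{-2}$. We get $\int G_\lambda(x,y)V(y)\,dy\le1$. By monotone convergence this also holds for $\lambda=0$.

Since $p_t\le(4\pi t)^{-1}$, we have $|(\lambda\partial_\lambda)^jG_\lambda|\lesssim1$ for $j=1,2$. So $\|G_\lambda(x,y)\|_*\lesssim1+G_0(x,y)$. Consequently $S=1-G_\lambda V$ satisfies
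$$\|Sv\|\lesssim\|v\|,\qquad S(1+R_{i\lambda}V)=1.$$

Let $b=R_1-R_i=\frac i4H_0^{(1)}(|x|)-\frac1{2\pi}K_0(|x|)$. The Bessel expansions show that $b\in C^1$, that $b(0)=i/4$, and that $b,\nabla b\in\mathcal P$. Hence $b_\lambda(x)=b(\lambda x)$ satisfies
$$\|b_\lambda\|\lesssim1,\qquad\|b_\lambda(x-y)-b_\lambda(x)\|\lesssim\min(1,\varepsilon|y|).\tag{7.8}$$
Since $R_\lambda=R_{i\lambda}+b_\lambda$ and $V\in L^1$, the equation for $f$ gives
$$f=S(h-r)-m\,Sb_\lambda,\qquad\|r\|\le o(1)\|f\|.\tag{7.9}$$

Put $\gamma(\lambda)=\int V\,S1$. By the symmetry of $G_\lambda$ and (7.8),
$$\int V\,Sb_\lambda=\int V\,(S1)\,b_\lambda=\tfrac i4\gamma+o(1)\quad\text{in norm}.$$
The function $\gamma$ is real, and $(\lambda\partial_\lambda)^j\gamma$ is bounded for $j\le2$. So $\|(1+i\gamma/4)^{-1}\|\lesssim1$ by (4.2).

Integrating (7.9) against $V$ now gives $\|m\|\lesssim\|h\|+o(1)\|f\|$. Then (7.9) gives (7.1). ∎

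## 8. Proof of the dispersive estimate

Assume the hypotheses of Proposition 9. All derivatives of $J_0(|x|)$ belong to $\mathcal P$. So for $|\beta|\le2$ the function
$$h(\lambda,x)=\lambda^{-|\beta|}\partial_y^\beta J_0(\lambda|x-y|)$$
satisfies $[h]\lesssim1$, uniformly in $y$.

Put $K(\lambda;x,y)=\Omega^{(x)}_\lambda J_0(\lambda|x-y|)$. Derivatives in $y$ commute with $\Omega_\lambda^{(x)}$. Proposition 9 therefore gives $[K(\cdot\,;x,\cdot)]\lesssim1$, uniformly in $x$. Applying the complex conjugate of Proposition 9 in the variable $y$ yields
$$\sup_{x,y}\|\mathcal E(\cdot\,;x,y)\|_*<\infty .$$

By (3.5), polarization and Lemma 6(a),
$$|\langle e^{itH}\chi_n(\sqrt H)P_{ac}\phi_1,\phi_2\rangle|\lesssim|t|^{-1}\|\phi_1\|_1\|\phi_2\|_1\qquad(\phi_1,\phi_2\in C_c^\infty).$$
Letting $n\to\infty$ and using density proves (D). This establishes Theorem 2 and the "if" part of Theorem 1. ∎

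## 9. Necessity and sharpness

**Lemma 10.** *Let $V\in\mathcal K$ and suppose that (D) holds. Then every zero mode $\psi$ satisfies*
$$\|P_{ac}(\zeta_R\psi)\|_\infty\lesssim R^{-1}\|\psi\|_{L^2(|x|<2R)}+\|\nabla\psi\|_{L^2(R<|x|<2R)}.\tag{9.1}$$

*Proof.* Let $\phi\in L^1\cap L^2$. The function $z\langle e^{izH}P_{ac}\phi,\phi\rangle$ is holomorphic in the upper half-plane, continuous up to the boundary, and $O(|z|)$. By (D), it is bounded by $C\|\phi\|_1^2$ on the real axis. By Phragmén–Lindelöf the same bound holds at $z=2it$, $t>0$.

By duality, $\|e^{-tH}P_{ac}\|_{2\to\infty}\lesssim t^{-1/2}$. Integrating against $e^{-t/R^2}dt$ gives
$$\|P_{ac}v\|_\infty\lesssim R\,\|(H+R^{-2})v\|_2\qquad(v\in D(H)).$$
Take $v=\zeta_R\psi$, for which $Hv=-2\nabla\zeta_R\cdot\nabla\psi-\psi\Delta\zeta_R$. ∎

**Lemma 11.** *If $V\in\mathcal K_{\log}$, then $1-P_{ac}$ has finite rank.*

*Proof.* Let $W=|V|1_{\{|x|>r\}}$, and put
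$$\Phi(x)=\frac18+\frac1{2\pi}\int\log\frac{\langle x\rangle\langle y\rangle}{|x-y|}\,W(y)\,dy.$$
The logarithm is nonnegative and $O(\kappa)$. So $\frac18\le\Phi\le\frac14$ for large $r$. Also
$$-\Delta\Phi=W-\pi^{-1}\|W\|_1\langle x\rangle^{-4}.$$
For real $v\in C_c^\infty$, test this equation against $v^2/\Phi$ and use $\nabla\Phi\cdot\nabla(v^2/\Phi)\le|\nabla v|^2$. The result is
$$\int Wv^2\le\tfrac14\int|\nabla v|^2+C\int\langle x\rangle^{-4}v^2.$$
The same inequality holds with $|V|-W$ in place of $W$, by the infinitesimal form bound applied to $\zeta_rv$.

Hence $H\ge-\frac12\Delta-C\langle x\rangle^{-4}$ as forms. It follows that the form of $-\frac12\Delta-(C+1)\langle x\rangle^{-4}$ is negative definite on the range of $1-P_{ac}=1_{(-\infty,0]}(H)$. This last operator has only finitely many negative eigenvalues [St]. So the range is finite dimensional. ∎

**Proof of the "only if" part of Theorem 1.** Assume (D), and let $\psi\in Z$. Let $\varphi=\zeta_{2R}-\zeta_{R/2}$. Testing $\Delta\psi=V\psi$ against $\varphi^2\bar\psi$ gives
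$$\int_{R<|x|<2R}|\nabla\psi|^2\lesssim(1+\|V\|_1)\sup_{|x|\ge R/2}|\psi|^2 .$$
Since $\psi\in C_0$, the right side of (9.1) tends to $0$ as $R\to\infty$. Thus $(1-P_{ac})(\zeta_R\psi)\to\psi$ in $L^2_{loc}$.

By Lemma 11 these functions lie in a fixed finite-dimensional subspace of $L^2$. Such a subspace is closed in $L^2_{loc}$. So $\psi\in L^2$, and there is no p-wave resonance. ∎

**Proof of Theorem 3.** Fix a smooth nondecreasing function $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Choose signs $\epsilon_n=\pm1$ whose partial sums $S_n$ are unbounded both above and below. Since $w=o(\log|x|)$, we can choose $U_1$ large and $U_{n+1}\ge4U_n$ so that
$$\sum_nU_n^{-1}\sup\{1+w(x):U_n\le\log|x|\le2U_n\}<\infty .$$

With $u=\log|x|$, define
$$\varphi(u)=\sum_n\epsilon_n\vartheta(u/U_n),\qquad\psi(x)=e^{\varphi(u)},\qquad V=\frac{\Delta\psi}\psi=\frac{q(u)}{|x|^2},$$
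where $q=\varphi''+(\varphi')^2$. Near the origin, $\psi=1$ and $V=0$.

The function $q$ is $O(U_n^{-2})$ on $[U_n,2U_n]$ and vanishes outside these intervals. So $V$ is smooth, $|V|\lesssim\langle x\rangle^{-2}\rho^{-2}$, and $\int(1+w)|V|<\infty$. For $U_1$ large we also have $|q|\le\frac12$. Since $\psi$ is a positive zero mode, $H\ge0$.

Let $\phi$ be a bounded zero mode. Its angular Fourier coefficients are bounded solutions of $\phi_j''=(j^2+q)\phi_j$ on the line $u\in\mathbb R$.

* If $j\ne0$, then $(|\phi_j|^2)''\ge|\phi_j|^2$. A bounded convex function on the line is constant, so $\phi_j=0$.
* The coefficient $\phi_0$ is constant for $u<U_1$, so it is a multiple of $e^\varphi$. Since $e^\varphi$ is unbounded, $\phi_0=0$.

So there is no nonzero bounded zero mode. As $D(H)=H^2\subset C_b$, zero is not an eigenvalue. By Corollary 5, $P_{ac}=1$.

Take $R=e^{3U_n}$. Then $\psi=e^{S_n}$ on $e^{2U_n}\le|x|\le2R$, and $\psi\le e^n$ on $|x|\le2R$. So the right side of (9.1) is $O(e^{S_n}+e^{n-U_n})$, which tends to $0$ along a subsequence. The left side is at least $\psi(0)=1$. By Lemma 10, (D) fails. ∎
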